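\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,booktabs}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\pp}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Polarized cscK surfaces with non-Ricci-flat bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct non-collapsed sequences of polarized constant scalar curvature K\"ahler surfaces along which the Ricci curvature concentrates, thus solving an existence problem raised by Zhang and Zhou. In contrast with the K\"ahler--Einstein case, every cyclic quotient singularity occurs on a non-collapsed limit.
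\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Non-collapsed limits of K\"ahler--Einstein surfaces have been a basic tool in complex geometry since Tian's work on del Pezzo surfaces \cite{Ti}. They are orbifolds, and the bubbles forming at their singular points are Ricci-flat ALE spaces. This severely restricts the singularities: only T-singularities occur, that is, quotient singularities with a $\Q$-Gorenstein smoothing \cite{KSB,Su}.

Orbifold compactness also holds for K\"ahler metrics of constant scalar curvature (cscK metrics) \cite{TV,CW}, but now the bubbles are only scalar-flat. If the K\"ahler class is allowed to vary, bubbles that are not Ricci-flat arise by shrinking exceptional curves \cite{AP}. In moduli theory, however, the class is that of an ample line bundle. Areas are then integers, so they cannot shrink, and the K\"ahler form of a bubble must be exact. The polarized degenerations constructed by Biquard and Rollin \cite{BR} are $\Q$-Gorenstein and have Ricci-flat bubbles.

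In their study of non-collapsed polarized cscK surfaces, Zhang and Zhou \cite{ZZ} raise the problem of finding a sequence with a bubble that is not Ricci-flat. Equivalently, the Ricci curvature should concentrate in $L^2$, which forces $K^2$ to jump in the limit. They propose two approaches: contracting a $(-3)$-curve, as in an example going back to Zariski and Donaldson, and smoothing a cscK orbifold in a non-$\Q$-Gorenstein way. We show that both lead to examples. With the terminology of \S\ref{sec: limits}, we prove:

\begin{thm}\label{thm: main}
Let $(X,L,\omega)$ be a polarized cscK surface with cyclic quotient singularities and let $\tilde X$ be its minimal resolution. Assume that
\[H^0(T_X)=H^2(T_X)=H^2(\OO_X)=0.\]
Then $X$ is the non-collapsed limit of smooth polarized cscK surfaces $(X_j,L_j,\omega_j)$ with $K_{X_j}^2=K_{\tilde X}^2$ and
\[\int_{X_j}|\Ric|^2=\int_X|\Ric|^2+8\pi^2\,(K_X^2-K_{\tilde X}^2).\]
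The last term is positive unless all the singularities of $X$ are rational double points.
\end{thm}

So there is no analogue of the restriction to T-singularities:

\begin{cor}\label{cor: all}
Every cyclic quotient singularity occurs on a non-collapsed limit of smooth polarized cscK surfaces. The limit can be chosen to be K\"ahler--Einstein.
\end{cor}

The phenomenon already appears for the classical Godeaux surfaces
\[W_t=\{x_1^5+x_2^5+x_3^5+x_4^5+t\,x_1^3x_3x_4=0\}/\mu_5,\qquad \zeta\cdot x_i=\zeta^ix_i.\]
Let $E\subset W_0$ be the image of the line $x_1+x_2=x_3+x_4=0$, and let $L_t$ be the deformation to $W_t$ of the line bundle $3K_{W_0}+E$.

\begin{thm}\label{thm: Godeaux}
For small $t\ne0$ the line bundle $L_t$ is ample and $c_1(L_t)$ contains a cscK metric. As $t\to0$ these metrics converge without collapsing to the K\"ahler--Einstein orbifold obtained by contracting $E$ to a point of type $\frac13(1,1)$. The bubble is a Stein surface which is not Ricci-flat, and $K^2$ jumps from $1$ to $\frac43$.
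\end{thm}

The main step is to construct, for every cyclic group, a scalar-flat K\"ahler ALE orbifold with exact K\"ahler form which is less singular than its asymptotic cone. Scalar-flat ALE metrics are known on resolutions \cite{L88,CS} and on small deformations of them \cite{Ho,HV}, in non-zero K\"ahler classes. For a few small groups, including $\frac13(1,1)$, Han and Viaclovsky \cite{HV} obtain existence throughout the K\"ahler cone by a continuity method. We use instead LeBrun's ansatz \cite{L91}, adding a monopole in the manner of Gibbons and Hawking \cite{GH} to flat $\C^2$ with a circle action of weights $(1,-m)$. The K\"ahler form is exact because the monopole lies on the same level of the moment map as the origin. The gluing analysis follows the scheme of \cite{AP,BR,Sz}. Non-cyclic singularities are not treated here.

\medskip
\noindent{\bf Notation and conventions:} We put $dd^c=\frac i2\partial\bar\partial$. On $\C^2$ we denote by $r$ the distance from the origin, by $g_0$, $J_0$, $\omega_0=dd^cr^2$ the flat structure, and by $\Delta$ the operator $\partial_x\partial_{\bar x}+\partial_y\partial_{\bar y}$. A tensor is $O(r^a)$ if its $k$-th derivatives are bounded by $C_kr^{a-k}$ for all $k\geq0$. The scalar curvature is denoted by $S$. Throughout, $\tau=7/4$.

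\section{Preliminaries}

\subsection{Non-collapsed limits}\label{sec: limits}
A \emph{polarized cscK surface} $(X,L,\omega)$ consists of a normal projective surface with quotient singularities, an ample line bundle and an orbifold cscK metric $\omega\in c_1(L)$. Its Sobolev constant $C_S(X)$ is the least constant such that
\[\|f\|_{L^4}^2\le C_S(X)\left(\|df\|_{L^2}^2+\|f\|_{L^2}^2\right)\quad\text{for all }f.\]
We call $X$ the \emph{non-collapsed limit} of a sequence $(X_j,L_j,\omega_j)$ if:
\begin{itemize}
\item the pairs $(X_j,L_j)$ have the same Hilbert polynomial as $(X,L)$;
\item the constants $C_S(X_j)$ are bounded;
\item $X_j\to X$ in the Gromov--Hausdorff sense, and the metrics and complex structures, pulled back by suitable embeddings, converge smoothly on compact subsets of $X_{\rm reg}$.
\end{itemize}
By Chern--Weil theory $8\pi^2K_X^2=\int_X(\frac12S^2-|\Ric|^2)$. The Hilbert polynomial determines the volume and $S$. So two polarized cscK surfaces $X$, $X'$ with the same Hilbert polynomial satisfy
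\begin{equation}\label{eq: energy}
\int_{X'}|\Ric|^2-\int_X|\Ric|^2=8\pi^2(K_X^2-K_{X'}^2).
\end{equation}
At a cscK metric, the linearization of $\varphi\mapsto S(\omega+dd^c\varphi)$ is a non-zero multiple of $\cD^*\cD$, where $\cD\varphi=\bar\partial\nabla^{1,0}\varphi$ (see \cite{Sz}).

\subsection{ALE orbifolds}\label{sec: ALE}
For us an \emph{ALE orbifold} is a complete connected K\"ahler orbifold surface $(M,g,J,\omega)$ with isolated singularities, which outside a compact set is identified with the end of a cyclic quotient $\C^2/\mu_n$ in such a way that
\[g=ng_0+O(r^{-\tau}),\qquad J=J_0+O(r^{-\tau}).\]
(The factor $n$ is a convenient normalization.) On such a space the scale invariant Sobolev inequality $\|f\|_{L^4}^2\le A_M\|df\|^2_{L^2}$ holds for compactly supported $f$. We use the standard theory of elliptic operators in weighted spaces \cite{LM}.

\begin{lem}\label{lem: potential}
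If $\omega$ is exact, then $\omega=dd^c\Phi$ with $\Phi=nr^2+O(r^{2-\tau})$.
\end{lem}
\begin{proof}
Extend $nr^2$ to a smooth function $\Phi_0$ on $M$, so that $\omega-dd^c\Phi_0=O(r^{-\tau})$. As $2-\tau\in(0,1)$, we can solve a Poisson equation to find $\psi=O(r^{2-\tau})$ such that $\beta=\omega-dd^c(\Phi_0+\psi)$ is trace-free. Then $\beta$ is exact and anti-self-dual, hence harmonic, and $\beta=O(r^{-\tau})$.

On the end, the coefficients of $\beta$ satisfy $\Delta\beta=O(r^{-11/2})$. Hence $\beta=r^{-2}\beta_0+O(r^{-3})$, where $\beta_0$ has constant coefficients. From $d\beta=0$ we get $dr\wedge\beta_0=0$ at every point, so $\beta_0=0$. Radial integration from infinity now gives a primitive of $\beta$ on the end which is $O(r^{-2})$. It extends to a global primitive, because $\beta$ is exact and the end has $b_1=0$. By Stokes' theorem $\int|\beta|^2=-\int\beta\wedge\beta=0$.
\end{proof}

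The next lemma is well known (cf.\ \cite{AP,BR}).

\begin{lem}\label{lem: Liouville}
Assume that $M$ is scalar-flat. If $\varphi$ is real, $\cD^*\cD\varphi=0$ and $|d\varphi|\le Cr^{-1/2}$ on the end, then $\varphi$ is constant.
\end{lem}
\begin{proof}
Elliptic estimates give $\varphi=O(r^{1/2})$, so $\Delta^2\varphi=O(r^{-4-5/4})$. The indicial roots of $\Delta^2$ on $\R^4$ are integers, and the solutions belonging to the root $0$ are $1$ and $\log r$. Therefore $\varphi=a\log r+b+O(r^{-1/2})$.

Since $S$ is constant, $\cD^*\cD\varphi$ is the divergence of a combination of $\nabla\Delta_g\varphi$ and $\Ric(\nabla\varphi)$. The flux of this field through a large sphere tends to a non-zero multiple of $a$, so $a=0$. We may now integrate $(\varphi-b)\cD^*\cD\varphi$ by parts and obtain $\cD\varphi=0$. Thus $Y=J\nabla\varphi$ is a Killing field, and $Y=O(r^{-3/2})$.

The second derivatives of a Killing field are determined by the curvature, so in the coordinates of the end
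\[|\partial^2Y|\le Cr^{-\tau}(r^{-2}|Y|+r^{-1}|\partial Y|).\]
Put $e(R)=\sup_{r\ge R}(r^{3/2}|Y|+r^{5/2}|\partial Y|)$. Integrating twice from infinity gives $e(R)\le CR^{-\tau}e(R)$. So $Y$ vanishes near infinity, and hence everywhere.
\end{proof}

\subsection{LeBrun's ansatz}\label{sec: ansatz}
Fix an integer $m\ge1$. We call a function on $\C^2$ \emph{invariant} if it is preserved by the circle action $(e^{i\lambda}x,e^{-im\lambda}y)$. Set
\[w=x^my,\quad z=|x|^2-m|y|^2,\quad N=|x|^2+m^2|y|^2,\quad u=(1-m)\log|x|^2,\]
and let $Z$ be the generator of the real flow $(e^{\lambda/2}x,e^{-m\lambda/2}y)$. Then $Zw=0$, $Zz=N$ and $Z\log|x|^2=1$. Where $x\neq0$, invariant functions are functions of $(w,z)$, and $\partial_z=N^{-1}Z$.

Let $s$ be a real invariant function on an open subset of $\{x\ne0\}$ with $V:=s_z>0$. Introduce an angle $\vartheta$, put $\xi=e^{s/2+i\vartheta}$, and consider the metric
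\begin{equation}\label{eq: ansatz}
\begin{aligned}
g&=V\left(\tfrac14dz^2+e^u|dw|^2\right)+V^{-1}\left(d\vartheta-\im(s_wdw)\right)^2\\
 &=V^{-1}\left|d\log\xi-s_wdw\right|^2+Ve^u|dw|^2.
\end{aligned}
\end{equation}
It is Hermitian for the complex structure with local coordinates $(w,\xi)$. It is unchanged if $(\xi,s)$ is replaced by $(\xi\, p(w),\,s+\log|p(w)|^2)$, where $p$ is holomorphic without zeros.

If $\xi=x$ and $s=\log|x|^2$, then $V=1/N$ and $d\log\xi-s_wdw=(\bar xdx-m\bar ydy)/N$, so that $g=g_0$. For any $s$, the Laplace--Beltrami operator of $g$ acts on functions of $(w,z)$ as $4(Ve^u)^{-1}\cA$, where
\[\cA\varphi=\varphi_{w\bar w}+(e^u\varphi_z)_z.\]
Applying this to $g_0$ we find $\cA=N^{-1}e^u\Delta$. In particular $\cA u=0$. The following is a special case of \cite[Prop.~1]{L91}.

\begin{lem}\label{lem: ansatz}
If $\Delta s=0$, then $g$ is K\"ahler and scalar-flat, with Ricci form $-i\partial\bar\partial u$.
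\end{lem}
\begin{proof}
Since $\cA s=0$, locally there is a real function $H(w,z)$ with $H_z=s$ and $H_{w\bar w}=-Ve^u$. In the complex structure $(w,\xi)$ we have
\[V\partial z=d\log\xi-s_wdw,\qquad \partial(zs-H)=z\,d\log\xi-H_wdw.\]
Differentiating once more shows that $dd^c(zs-H)$ is the fundamental form of $g$. The determinant of $g$ in the coordinates $(w,\log\xi)$ is $e^u$, and $u$ is $g$-harmonic because $\cA u=0$.
\end{proof}

We need a form of \eqref{eq: ansatz} that makes sense on both axes. Let $h$ be a real invariant function with $f:=1+Zh>0$. Then
\[T_h(x,y)=(e^{h/2}x,\,e^{-mh/2}y)\]
is an equivariant local diffeomorphism preserving $w$. For an integer $c>0$ take $s=c(\log|x|^2+h)$ and $\vartheta=c\arg x$, so that $\xi=T_h^*(x^c)$. Then $V=cf/N$. Writing $\partial$ for the operator of $J_0$ and using $\partial h=h_wdw+h_z\partial z$, we get
\[d\vartheta-\im(s_wdw)=c\left(fN^{-1}\im\partial z-\im\partial h\right).\]
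Comparison with the case of $g_0$ gives
\begin{equation}\label{eq: regular}
\begin{aligned}
g/c&=f\left(g_0-N^{-1}(\im\partial z)^2\right)+Nf^{-1}\left(fN^{-1}\im\partial z-\im\partial h\right)^2\\
&=fg_0-2\im\partial z\cdot\im\partial h+Nf^{-1}(\im\partial h)^2 .
\end{aligned}
\end{equation}
The second line is smooth wherever $h$ is, and equals $g_0$ at the origin. Away from the origin the first line is positive definite: the kernel of its first summand is spanned by the generator of the circle action, on which the form in the last bracket has value $1$. Note that \eqref{eq: regular} does not require $h$ to be harmonic.

\section{The bubbles}

Fix coprime integers $n>q\ge1$ and put $m=n-q$. Let $C=\C^2/\mu_n$ be the singularity $\frac1n(1,q)$. The group $\mu_n$ is contained in the circle of \S\ref{sec: ansatz}.

\subsection{The complex surfaces}\label{sec: model}
Consider the ring
\[\C[t,w,\xi]\ \oplus\ \bigoplus_{j>0}\C[t,w]\cdot\xi^{-j}(w-t)^jw^{\lceil jq/m\rceil}.\]
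It is free over $\C[t]$ and finite over $\C[t,\xi,\eta]$, where $\eta=\xi^{-m}(w-t)^mw^q$. Its spectrum is a flat family $\cM\to\C$, one of Altmann's homogeneous deformations \cite{Al}. The fibre $M_0$ is $C$, with $\xi=x^n$, $w=x^my$ and $\eta=y^n$. For $t\ne0$, localizing the ring gives four charts on the fibre $M_t$. In the first three $w=x^my$, and the finite groups act as subgroups of the circle.
\begin{center}
\begin{tabular}{lll}
\toprule
Open set & Isomorphic to & Coordinates\\
\midrule
$U_0=\{w\ne t\}$ & $\{x^my\ne t\}/\mu_q$ & $\xi=x^q$\\
$U_1=\{\xi\ne0\}$ & $(\C^*\times\C)/\mu_n$ & $\xi=x^n$\\
$U_2=\{\eta\ne0\}$ & $(\C\times\C^*)/\mu_n$ & $\xi w/(w-t)=x^n$\\
$U_3=\{w\ne0\}$ & an open subset of $\C^2$ & $\xi$ and $(w-t)/\xi$\\
\bottomrule
\end{tabular}
\end{center}
The complement of $U_1\cup U_2$ consists of the origins $Q_0\in U_0$ and $Q_1\in U_3$. So $M_t$ is smooth apart from $Q_0$, which is of type $\frac1q(1,-n)$. If $n/q=[b_1,\dots,b_l]$ is the Hirzebruch--Jung continued fraction, then $Q_0$ corresponds to $[b_2,\dots,b_l]$. It is a smooth point if $l=1$.

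The divisor of $\xi$ is $qD_0+D_1$, where the $D_i\cong\C$ are disjoint and $Q_i\in D_i$. Since $U_1\cong\C^*\times\C$, the Euler number of $M_t$ is $2$.

Next we identify the ends of $M_t$ and $C$. Put $\eps=|t|^{1/(m+1)}$. Let $\chi$ be a smooth function of $|y|/|x|$, equal to $0$ for $|y|\le|x|/2$ and to $1$ for $|y|\ge2|x|$. Fix a large constant $R_0$ and define $\Psi_t\colon\{r\ge R_0\eps\}\subset C\to M_t$ as follows. On the cone $\{|y|<3|x|\}$ it is given in the chart $U_1$ by
\[(x,y)\mapsto\left(x(1-t/w)^{\chi/n},\ y(1-t/w)^{-m\chi/n}\right).\]
On the cone $\{|x|<3|y|\}$ it is given in the chart $U_2$ by the same formula, with $\chi-1$ in place of $\chi$. Wherever the exponent is non-zero, $|w|$ is comparable to $r^{m+1}$, so the principal branch is defined. The two definitions agree, and each differs from the identity by $O(|t|r^{-m})$.

The function $|\xi|+|\eta|$ is proper on $M_t$. A point where it is large lies well inside the first cone if $|\eta|\le|\xi|$, and well inside the second one otherwise. So $\Psi_t$ is a diffeomorphism onto the end of $M_t$, and
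\begin{equation}\label{eq: J}
\Psi_t^*J-J_0=O\left((\eps/r)^{m+1}\right).
\end{equation}
Finally, if $\lambda^{m+1}=t$, then $(w,\xi)\mapsto(tw,\lambda^n\xi)$ is an isomorphism $M_1\to M_t$. Under $\Psi_1$ and $\Psi_t$ it corresponds to multiplication by $\lambda$ on $C$. From now on $M=M_1$.

\subsection{A harmonic function}
Let $\Gamma=\{w=1\}\subset\C^2$. It is the union of $\Gamma_\pm=\Gamma\cap\{\pm z\ge0\}$, which meet in an orbit $\gamma$ of the circle. Let $\kappa$ be the value of $e^u$ on $\gamma$, and put $\rho=(z^2+4\kappa|w-1|^2)^{1/2}$.

\begin{lem}\label{lem: harmonic}
There is an invariant harmonic function $v$ on $\C^2\setminus\Gamma_-$ such that $v'=v-\log|w-1|^2$ extends to a harmonic function on $\C^2\setminus\Gamma_+$, and:
\begin{enumerate}
\item[(i)] as $r\to\infty$, we have $v=m\log|x|^2+O(r^{-\tau})$ for $|y|\le4|x|$, and $v'=-\log|y|^2+O(r^{-\tau})$ for $|x|\le4|y|$;
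\item[(ii)] near $\gamma$, in the coordinates $(w,z)$, we have $v=\log(\rho+z)+{\rm const}+O(\rho^{1/2})$;
\item[(iii)] the function $F=Zv=Zv'$ is non-negative on $\C^2\setminus\gamma$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The distribution $\Delta\log|w-1|^2$ is a measure on $\Gamma$. Let $\nu$ be its restriction to $\Gamma_-$. Let $v_0$ be the function
\[m\log|x|^2+\chi\log|1-1/w|^2,\]
cut off radially so as to vanish on a large ball. For $r\gg0$ it equals $m\log|x|^2$ where $\chi=0$, and $\log|w-1|^2-\log|y|^2$ where $\chi=1$. Near infinity the first region contains $\Gamma_+$ and the second contains $\Gamma_-$. So outside a compact set the distribution $\nu-\Delta v_0$ is smooth and $O(r^{-m-3})$. Its Newton potential $v_1$ is invariant and $O(r^{-\tau})$. Then $v=v_0+v_1$ satisfies $\Delta v=\nu$, which gives the first assertion, and (i) holds.
\medskip

(ii) We have $\cA v=\mathbf 1_{z<0}\,\partial_w\partial_{\bar w}\log|w-1|^2$. The operator $\cA_0=\partial_w\partial_{\bar w}+\kappa\partial_z^2$ is a multiple of the Laplacian of the Euclidean $3$-space with radius $\rho$. The function $\log(\rho+z)$ is $\cA_0$-harmonic off the half-line $\{w=1,z\le0\}$, and
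\begin{equation}\label{eq: string}
\log(\rho+z)=\log(4\kappa|w-1|^2)-\log(\rho-z).
\end{equation}
Hence $\cA_0\log(\rho+z)-\cA v$ is supported at the point $\rho=0$. Being homogeneous of degree $-2$, it vanishes. So $e=v-\log(\rho+z)$ satisfies
\[\cA e=-\partial_z\left((e^u-\kappa)/\rho\right)=O(\rho^{-1}).\]
The right-hand side is locally in $L^2$, so $e\in W^{2,2}\subset C^{1/2}$. Interior estimates on balls of radius $\rho/2$ give (ii).
\medskip

(iii) The function $F$ is smooth on $\C^2\setminus\gamma$ and vanishes at the origin. It tends to $m$ at infinity by (i), and to $+\infty$ at $\gamma$ by (ii).

Differentiating $\cA v=0$ and $\cA\log|x|^2=0$ with respect to $z$, we see that both $F/N$ and $1/N$ solve $V_{w\bar w}+(e^uV)_{zz}=0$. Their quotient therefore satisfies
\[N\Delta F-2\re\left(N_xF_{\bar x}+N_yF_{\bar y}\right)+(1-m)ZF=0.\]
By continuity this equation also holds on the axes. It is elliptic away from the origin and has no term of order zero. By the strong maximum principle $F$ has no negative minimum, so $F\geq0$.
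\end{proof}

\subsection{The metric}

\begin{prop}\label{prop: bubble}
The surface $M$ carries a scalar-flat K\"ahler orbifold metric $\omega_M$ which is ALE with respect to $\Psi_1$. Moreover:
\begin{enumerate}
\item[(i)] $\omega_M=dd^c\Phi$ with $\Phi=nr^2+O(r^{2-\tau})$;
\item[(ii)] $\omega_M$ is Ricci-flat only if $q=n-1$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $s=q\log|x|^2+v$. By Lemma \ref{lem: harmonic} we have $Zs=q+F\ge q$. So for $w\ne0,1$ the map $z\mapsto s$ is a diffeomorphism of $\R$. By Lemma \ref{lem: ansatz}, formula \eqref{eq: ansatz} defines a scalar-flat K\"ahler metric $g$ on the dense open set $\{w\ne0,1\}$ of $M$. We extend it chart by chart.
\medskip

\emph{The charts $U_0$, $U_1$ and $U_2$.} Put
\[h_0=\frac vq,\qquad h_1=\frac{v-m\log|x|^2}{n},\qquad h_2=\frac{v'+\log|y|^2}{n}.\]
These functions are smooth near the origin, on $\{x\ne0\}\setminus\Gamma_-$ and on $\{y\ne0\}\setminus\Gamma_+$, respectively. They satisfy $1+Zh_i\ge q/n$ and
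\begin{gather*}
s=q(\log|x|^2+h_0)=n(\log|x|^2+h_1),\\
s+\log|w/(w-1)|^2=n(\log|x|^2+h_2).
\end{gather*}
So in the chart $U_i$ the tensor $T_{h_i}^*g$ is given by \eqref{eq: regular}, with $c=q$ for $i=0$ and $c=n$ for $i=1,2$. It is smooth and positive definite.

The map $T_{h_0}$ is a diffeomorphism near the origin, so $g$ is an orbifold metric at $Q_0$. On each flow line of $Z$, the map $T_{h_i}$ is increasing with derivative at least $q/n$. Two of the lines are incomplete. Along $\Gamma\setminus\Gamma_-$ we have $h_1\to-\infty$ at $\gamma$, and along $\Gamma\setminus\Gamma_+$ we have $h_2\to+\infty$ at $\gamma$, by Lemma \ref{lem: harmonic}(ii) and \eqref{eq: string}. Hence $T_{h_1}$ and $T_{h_2}$ are diffeomorphisms onto $\C^*\times\C$ and $\C\times\C^*$. So $g$ is smooth on $U_1\cup U_2$.

On the two cones of Lemma \ref{lem: harmonic}(i) we have $h_i=O(r^{-\tau})$. Therefore $T_{h_i}={\rm id}+O(r^{1-\tau})$ and $T_{h_i}^*g=ng_0+O(r^{-\tau})$ there. It follows that $\Psi_1^*g=ng_0+O(r^{-\tau})$. Together with \eqref{eq: J}, this is the ALE condition.
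\medskip

\emph{The point $Q_1$.} Introduce $(a,b)\in\C^2$ by
\[ab=\sqrt\kappa\,(w-1),\qquad |a|^2-|b|^2=z,\qquad \arg a=\vartheta,\]
and put $d=|(a,b)|$. Then $\rho=d^2$ and $\rho+z=2|a|^2$. By Lemma \ref{lem: harmonic}(ii), $s=\log|a|^2+h$ with $h={\rm const}+O(d)$.

Apply \eqref{eq: regular} to the variables $(a,b)$, with $m=c=1$. It computes the tensor $g-V(e^u-\kappa)|dw|^2$, and the subtracted term is $O(d^2)$. Hence $g=|da|^2+|db|^2+O(d)$. The holomorphic coordinates
\[\left(\xi,\ \sqrt\kappa\,(w-1)/\xi\right)=(e^{h/2}a,\ e^{-h/2}b)\]
are related to $(a,b)$ by a local $C^{1,1}$ diffeomorphism. So in these coordinates $g$ extends over $Q_1$ as a positive definite Lipschitz metric.

Away from $Q_1$, the metric and the function $G=\log\det(g_{i\bar j})$ satisfy
\[g^{k\bar l}G_{k\bar l}=0,\qquad g^{k\bar l}\partial_k\partial_{\bar l}\,g_{i\bar j}=G_{i\bar j}+g^{k\bar l}g^{p\bar s}\,\partial_kg_{i\bar s}\,\partial_{\bar l}g_{p\bar j}.\]
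As the first derivatives are bounded, the first equation holds weakly across $Q_1$ and gives $G\in W^{2,p}$ for all $p<\infty$. The second then gives $g\in W^{2,p}$ in the same way. By Schauder theory $g$ is smooth.
\medskip

(i) Since $H^2(U_1,\R)=0$, the group $H^2(M,\R)$ is spanned by the classes of $D_0$ and $D_1$. As $qD_0+D_1$ is principal, $[\omega_M]=k[D_1]$ for some $k\in\R$.

Let $\Sigma$ be the closure of $\{z=0,\ 0<w<1\}$. It is a piecewise $C^1$ sphere joining $Q_0$ to $Q_1$. It is a union of circle orbits in a level set of the moment map, which is a multiple of $z$, so $\omega_M$ vanishes on it. On the other hand $\Sigma$ meets $D_1$ only at $Q_1$, where $\Sigma=\{b=\bar a\}$ and $D_1=\{a=0\}$ are transverse. Hence $k=0$, and Lemma \ref{lem: potential} applies.
\medskip

(ii) On $U_1$ we have $u=(1-m)(\frac1n\log|\xi|^2-h_1)$. Suppose that $m>1$ and $g$ is Ricci-flat. Then $h_1$ is an invariant pluriharmonic function on $U_1$, so it has the form $c\log|\xi|+\re p(w)$. It tends to $0$ as $\xi\to\infty$ for every fixed $w$, so it vanishes identically. This is impossible, because $h_1$ is unbounded near $\gamma$.
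\end{proof}

\section{The degenerations: proof of Theorems \ref{thm: main}, \ref{thm: Godeaux} and Corollary \ref{cor: all}}

Let $(X,L,\omega)$ be a polarized cscK surface and let $P\in X$ be a point of type $\frac1n(1,q)$. Consider a proper flat deformation $(\cX,\cL)$ of $(X,L)$ over a disc, with fibres $(X_t,L_t)$. We call it \emph{adapted} if:
\begin{itemize}
\item it is locally trivial at the singular points other than $P$;
\item its germ at $P$ is identified, over the disc, with the germ of $\cM$ at the vertex of $C$, in such a way that $\omega=n\omega_0$ at $P$.
\end{itemize}

\begin{prop}\label{prop: gluing}
Assume that $H^0(T_X)=0$ and let $(\cX,\cL)$ be an adapted deformation. Then for small $t\ne0$ there is an orbifold cscK metric $\omega_t\in c_1(L_t)$. As $t\to0$, the surface $X$ is the non-collapsed limit of the $X_t$, and
\begin{equation}\label{eq: Sobolev}
\limsup_{t\to0}C_S(X_t)\le\max\{C_S(X),A_M\}.
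\end{equation}
The rescaled metrics $\eps^{-2}\omega_t$, based at $Q_1$, converge to $(M,\omega_M)$.
\end{prop}
\begin{proof}
\emph{Step 1: an approximate solution.} Fix a small $r_0$. Away from $P$ the family is locally trivial. So we can extend $\Psi_t$ from $\{R_0\eps\le r\le r_0\}$ to an orbifold embedding of $X\setminus\{r<R_0\eps\}$ in $X_t$, depending smoothly on $t$. We use it to identify these sets. Outside $\{r<r_0\}$ the complex structures differ by $O(|t|)$. Choose a smooth weight $\sigma$ on $X_t$ which equals $r$ for $R_0\eps\le r\le r_0$, is comparable to $\eps$ inside this region and is comparable to $1$ outside it.

Choose a Hermitian metric on $\cL$ which is flat near the singular points of $X$, and let $\theta$ be its Chern form. Write $\omega=\theta|_X+dd^c\psi_0$. We absorb the pluriharmonic part of the $2$-jet of $\psi_0$ at $P$ in the Hermitian metric, so that $\psi_0=nr^2+O(r^3)$. Transporting $\eps^2\Phi$ from $M$ to $M_t$, we obtain a potential $\Phi_t=nr^2+O(\eps^\tau r^{2-\tau})$.

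Put $R=\eps^{4/5}$. Let $\psi_t$ be $\Phi_t$ on the part of $X_t$ bounded by $r=R$, let it be $\psi_0$ beyond $r=2R$, and interpolate with a cut-off function of $r/R$. Set
\[\omega_t'=\theta|_{X_t}+dd^c\psi_t\in c_1(L_t).\]
On $\{\sigma\le R\}$ this is $\eps^2\omega_M$. On $\{\sigma\ge R\}$, by \eqref{eq: J} and because $m+1>\tau$, it differs from $\omega$ by $O((\eps/\sigma)^\tau)$, plus a term of size $R$ supported in $\{R\le\sigma\le2R\}$. Each derivative costs a factor $\sigma^{-1}$. So $\omega_t'$ is a K\"ahler metric with bounded geometry at the scale $\sigma$, in orbifold charts.

Fix $\alpha\in(0,1)$. Let $\|\cdot\|_{k,\delta}$ be the weighted $C^{k,\alpha}$ norm which bounds $\sigma^{j-\delta}|\nabla^j\cdot|$ for $j\le k$, together with the corresponding H\"older seminorm. With $S_0=S(\omega)$, the above estimates give
\begin{equation}\label{eq: error}
\|S(\omega'_t)-S_0\|_{0,-7/2}\le C\left(R^{7/2}+R^{3/2}(\eps/R)^{\tau}+R^{5/2}\right)\le C\eps^{3/2+1/20}.
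\end{equation}

\emph{Step 2: the linear estimate.} Let $\Lambda_t$ be the linearization of the scalar curvature at $\omega_t'$. For functions modulo constants put $\|\varphi\|=\|d\varphi\|_{3,-1/2}$. We claim that
\begin{equation}\label{eq: linear}
\|\varphi\|+|c|\le C\,\|\Lambda_t\varphi-c\|_{0,-7/2}
\end{equation}
for all $\varphi$, all $c\in\R$ and all small $t\ne0$, with $C$ independent of $t$.

If not, there are $t_j\to0$ and $(\varphi_j,c_j)$ for which the left-hand side is $1$ and the norm on the right tends to $0$. After adding constants to the $\varphi_j$, a subsequence converges on $X\setminus\{P\}$ to a solution of $\Lambda_0\varphi=c$ with $|d\varphi|\le Cr^{-1/2}$. Near $P$ the function $\varphi$ differs from a constant by at most $Cr^{1/2}$. Cutting off a test function at radius $\delta$ therefore produces an error of size $\delta^{1/2}$. So the equation holds weakly in the orbifold chart, and $\varphi$ is smooth. Integration gives $c=0$ and then $\cD\varphi=0$. Since $H^0(T_X)=0$, the function $\varphi$ is constant.

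Thus $c_j\to0$ and $\|\varphi_j\|\to1$. By the Schauder estimates at the scale $\sigma$, there are points $p_j$ at which $\sigma^{1/2}|d\varphi_j|$ is bounded away from $0$. By the previous paragraph $\sigma_j:=\sigma(p_j)\to0$. Rescale the metrics by $\sigma_j^{-2}$ and consider $\sigma_j^{-1/2}(\varphi_j-\varphi_j(p_j))$. A subsequence converges to a non-constant function $\varphi$, and there are two cases.
\begin{itemize}
\item If $\sigma_j/\eps_j$ is bounded, then $\varphi$ is defined on $M$ and contradicts Lemma \ref{lem: Liouville}.
\item If $\sigma_j/\eps_j\to\infty$, then $\varphi$ lifts to a biharmonic function on $\C^2\setminus\{0\}$ with $|d\varphi|\le Cr^{-1/2}$. The origin is removable as before. The derivatives of $\varphi$ are then entire biharmonic functions tending to $0$, so they vanish, which is again a contradiction.
\end{itemize}
This proves \eqref{eq: linear}. The map $(\varphi,c)\mapsto\Lambda_t\varphi-c$ from $(C^{4,\alpha}/\R)\times\R$ to $C^{0,\alpha}$ has index zero. So it is invertible, with uniformly bounded inverse.
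\medskip

\emph{Step 3: the solution.} Write $S(\omega_t'+dd^c\varphi)=S(\omega'_t)+\Lambda_t\varphi+\mathcal Q(\varphi)$. We have $\|dd^c\varphi\|_{2,0}\le C\eps^{-3/2}\|\varphi\|$. When this quantity is small for $\varphi$ and $\varphi'$, Taylor's formula at the scale $\sigma$ gives
\[\|\mathcal Q(\varphi)-\mathcal Q(\varphi')\|_{0,-7/2}\le C\eps^{-3/2}\left(\|\varphi\|+\|\varphi'\|\right)\|\varphi-\varphi'\|.\]
By \eqref{eq: error} and \eqref{eq: linear}, the contraction principle yields a solution of
\[S(\omega_t'+dd^c\varphi)=S_0+c,\qquad \|\varphi\|+|c|\le C\eps^{3/2+1/20}.\]
The metric $\omega_t=\omega_t'+dd^c\varphi$ satisfies $\|\omega_t-\omega_t'\|_{2,0}\le C\eps^{1/20}$. By elliptic regularity it is smooth, it converges smoothly to $\omega$ away from $P$, and $\eps^{-2}\omega_t$ converges smoothly to $\omega_M$. The region $\{\sigma\le 2R\}$ has diameter at most $CR$, so $X_t\to X$ in the Gromov--Hausdorff sense. The Hilbert polynomial is constant by flatness.
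\medskip

\emph{Step 4: the Sobolev constant.} Choose a function $\phi$ of $\log\sigma/\log\eps$ which is $0$ for $\sigma\le\eps^{9/10}$ and $\pi/2$ for $\sigma\ge R$. Then $\|d\phi\|_{L^4}^4\le C|\log\eps|^{-3}$. Given $f$, put $f_1=f\cos\phi$ and $f_2=f\sin\phi$. Up to a factor $1+o(1)$, the metric $\omega_t$ equals $\eps^2\omega_M$ on the support of $f_1$ and $\omega$ on the support of $f_2$. Let $B$ be the right-hand side of \eqref{eq: Sobolev}. Since $|df_1|^2+|df_2|^2=|df|^2+f^2|d\phi|^2$, we get
\begin{align*}
\|f\|_{L^4}^2&\le\|f_1\|_{L^4}^2+\|f_2\|_{L^4}^2\\
&\le(B+o(1))\left(\|df\|_{L^2}^2+\|f\|_{L^2}^2+\|d\phi\|_{L^4}^2\|f\|_{L^4}^2\right).
\end{align*}
The last term can be absorbed on the left, and \eqref{eq: Sobolev} follows.
\end{proof}

\begin{lem}\label{lem: adapted}
Assume that $H^0(T_X)=H^2(T_X)=H^2(\OO_X)=0$. Then an adapted deformation exists, and its fibres satisfy the same vanishing conditions for small $t$.
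\end{lem}
\begin{proof}
After a linear change of coordinates commuting with $\mu_n$, we may assume that $\omega=n\omega_0$ at $P$. Since $H^2(T_X)=0$, any collection of deformations of the singular points is induced by a deformation of $X$ (see \cite[\S6]{W81}). This gives $\pi\colon\cX\to{\rm disc}$. Since $H^2(\OO_X)=0$, the line bundle $L$ extends to $\cX$ after shrinking the disc. For small $t$ it is ample on $X_t$, and $H^2(\OO_{X_t})=0$.

By Serre duality, the other two conditions say that $T$ and $\Omega^1\otimes K$ have no sections on $X_{\rm reg}$. Let $\cF$ be the reflexive extension to $\cX$ of either of the corresponding relative sheaves. Then $\cF/t\cF$ is torsion-free on $X$, so it has no sections. By Nakayama's lemma $\pi_*\cF=0$ near $0$. By generic base change, $H^0(\cF|_{X_t})=0$ for small $t\neq0$. For $t\ne0$ the family is locally trivial, so $\cF|_{X_t}$ is reflexive. This gives the two conditions on $X_t$.
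\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $\ell(X)$ be the number of exceptional curves of $\tilde X\to X$. Fix a bound $n_0$ for the orders of the local groups of $X$, and let $A$ be the largest of the finitely many constants $A_M$ with $n\le n_0$. We prove by induction on $\ell(X)$ that $X$ is the non-collapsed limit of smooth surfaces $X_j$ with
\[\limsup C_S(X_j)\le\max\{C_S(X),A\},\qquad e(X_j)=e(X)+\ell(X),\]
where $e$ denotes the Euler number. If $\ell(X)=0$ we take the constant sequence.

Otherwise choose a singular point $P$ and apply Lemma \ref{lem: adapted} and Proposition \ref{prop: gluing}. The resulting surfaces $X_t$ satisfy the hypotheses of the theorem. By \S\ref{sec: model} their local groups have order at most $n_0$, and
\[\ell(X_t)=\ell(X)-1,\qquad e(X_t)=e(X)+1.\]
By induction the claim holds for each $X_t$. In view of \eqref{eq: Sobolev}, a diagonal sequence proves it for $X$.

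Now $e(X_j)=e(\tilde X)$, and $\chi(\OO_{X_j})=\chi(\OO_X)=\chi(\OO_{\tilde X})$ because quotient singularities are rational. Noether's formula gives $K_{X_j}^2=K_{\tilde X}^2$, and \eqref{eq: energy} gives the identity for the Ricci curvature. Finally, $K^2_{\tilde X}-K_X^2$ is the square of the discrepancy divisor. It is negative unless this divisor is zero, that is, unless $X$ has only rational double points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: all}]
Given $\frac1n(1,q)$, let $\zeta$ be a primitive $n$-th root of unity. Let the dihedral group $G$ of order $2n$ act on $\pp^1\times\pp^1$ by
\[(a,b)\mapsto(\zeta a,\zeta^qb),\qquad (a,b)\mapsto(1/a,1/b).\]
It acts faithfully on each factor, so its non-trivial elements have isolated fixed points. The quotient $X$ has singular points of types $\frac1n(1,q)$ and $\frac1n(1,-q)$, and four further nodes. The product of two equal round metrics descends to a K\"ahler--Einstein metric on $X$. After scaling, it represents a Cartier multiple of $-K_X$.

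The cohomology groups of $T_X$ and $\OO_X$ are the $G$-invariant parts of those of $\pp^1\times\pp^1$. So $H^2(T_X)=H^2(\OO_X)=0$. Also $H^0(T_X)=0$, because $G$ preserves no non-zero holomorphic vector field on either factor. Hence Theorem \ref{thm: main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: Godeaux}]
For small $t$ the surface $W_t$ is smooth, with ample canonical class, $K^2=1$ and $h^1(\OO)=h^2(\OO)=0$. In particular $3K_{W_0}+E$ extends uniquely to the family. The line $\{(a,-a,b,-b)\}$ is disjoint from its translates, so $E$ is a smooth rational curve with $K\cdot E=1$ and $E^2=-3$.

Let $X$ be the contraction of $E$ to a point $P$. The divisor $3K_X$ is Cartier and pulls back to $3K_{W_0}+E$, which has square $12$ and is positive on every irreducible curve other than $E$. So $L=3K_X$ is ample and $K_X^2=\frac43$. By the orbifold Aubin--Yau theorem \cite{Ko} there is a K\"ahler--Einstein metric $\omega\in c_1(L)$. Its Ricci curvature is negative, so $H^0(T_X)=0$. Since the singularity is rational, the family $W_t$ blows down to a flat deformation $\cX$ of $X$ \cite{Ri}. The line bundle is trivial near $E$, so it descends to $\cX$, and it is ample on the nearby fibres.

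Choose coordinates at $P$ with $\omega=3\omega_0$ there. The versal deformation of $\frac13(1,1)$ is ${\rm SL}_2$-equivariant, its base is the standard representation $\C^2$, and its fibres over non-zero points are smooth \cite{Pi}. Let $\alpha(t)\in\C^2$ be the arc inducing $\cX$. We claim that $\alpha'(0)\ne0$.

The resolution contains no $(-2)$-curve, so the blow-down map on first order deformations is injective \cite{BW,W75}. If $\alpha'(0)=0$, a neighbourhood of $E$ would therefore deform trivially to first order, and the line would move with the quintic to first order. This would express $x_1^3x_3x_4=-a^3b^2$ as an element of the ideal $(a^4,b^4)$, which is impossible. So $\alpha'(0)\neq0$ and $X_t$ is smooth for small $t\ne0$. As $W_t$ is minimal, $X_t=W_t$.

The family $\cM$ for $(n,q)=(3,1)$ is also a smoothing. So it is induced by an arc $\beta(t)$ vanishing to some finite order $k$. Choose $c$ such that the leading coefficients of $\alpha(ct^k)$ and $\beta(t)$ have the same norm. Complete $t^{-k}\alpha(ct^k)$ and $t^{-k}\beta(t)$ to holomorphic unimodular frames which are orthogonal at $t=0$. Comparing the two frames, we obtain a holomorphic arc $g(t)\in{\rm SL}_2$ with
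\[g(t)\,\alpha(ct^k)=\beta(t),\qquad g(0)\in{\rm SU}(2).\]
Hence $\cX$ becomes adapted after the base change $t\mapsto ct^k$. The theorem now follows from Propositions \ref{prop: gluing} and \ref{prop: bubble}(ii).
\end{proof}

\end{document}
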